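\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MS}{\mathcal{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}

\numberwithin{equation}{section}

\title[Prescribed torsion subgroups]{Abelian surfaces with a prescribed subgroup of $7$- or $11$-torsion}
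\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be a representation of the absolute Galois group of a number field $K$ into $\GL_2(\F_p)$, with cyclotomic determinant. It is known that for $p\ge 7$ such a representation need not come from an elliptic curve. We prove that for $p=7$ and $p=11$ it always occurs in the $p$-torsion of infinitely many abelian surfaces over $K$ with geometric endomorphism ring $\Z$. For every $K$ and every $p\ge 13$, some $\rho$ occurs in no abelian surface. The positive results come from the moduli space of $(1,p)$-polarized abelian surfaces with level structure: its twist by $\rho$ is always rational over $K$ for $p=7$, and always unirational over $K$ for $p=11$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Fix a number field $K$, a prime $p$, and a continuous representation
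\begin{equation}\label{rho}
\rho:\Gal(\Kbar/K)\longrightarrow \GL_2(\F_p)
\end{equation}
whose determinant is the mod $p$ cyclotomic character. Say that $\rho$ \emph{occurs} in an abelian variety $A$ over $K$ if it is a subrepresentation of $A[p]$. How small can the dimension of $A$ be taken?

The situation in dimension one is understood. For $p\le5$ every $\rho$ occurs in an elliptic curve, the case $p=5$ being due to Shepherd-Barron and Taylor \cite{ST}. For $p\ge7$, Dieulefait \cite{Die} and Calegari \cite{Cal} gave representations over $\Q$ which do not. Later work in higher dimension prescribes the whole of $A[p]$ as a representation into $\GSp_{2g}(\F_p)$. For surfaces this is possible when $p\le3$ \cite[\S10.2]{BCGP}, and Chidambaram \cite{Chi} showed that over $\Q$ it is not always possible when $p\ge5$. These results leave open the case of \eqref{rho} in dimension two, and we know of no earlier result asserting that all $\rho$ occur in surfaces for any $p\ge 7$. Our main result, Theorem~\ref{main}, settles this case:
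\[
\textit{every $\rho$ occurs in an abelian surface over $K$ if and only if $p\le 11$.}
\]

Section~\ref{heis} attaches to $\rho$ a Heisenberg group acting on $\PP^{p-1}_K$, and reduces the existence problem to finding an invariant surface there. Section~\ref{seven} finds such surfaces for $p=7$, by linear algebra with twisted cubics. Section~\ref{eleven} finds them for $p=11$, using the recent theorem of Alexeev and Schreieder \cite{AS} that Pfaffian cubic surfaces have rational points. Section~\ref{numberfields} constructs the counterexamples for $p\ge13$ and assembles the main theorem. Section~\ref{complements} has two complements, on gluing and on dimension three.

\subsection{Moduli spaces}
A polarization of type $(1,p)$ on an abelian surface has a kernel of order $p^2$, which carries a perfect alternating pairing with values in $\mu_p$. The Galois action on this kernel is therefore of the form \eqref{rho}. We prescribe this kernel and leave the rest of the $p$-torsion free.

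The resulting moduli space is a twist of the threefold $\MA_p^{\rm lev}$ of $(1,p)$-polarized surfaces with canonical level structure. Over $\C$, Manolache and Schreyer \cite{MS} proved that $\MA_7^{\rm lev}$ is birational to a Fano threefold of genus $12$, and they gave a rational parametrization over $\Q$ of the untwisted model. Gross and Popescu \cite{GP} proved that $\MA_{11}^{\rm lev}$ is birational to a Fano threefold of genus $8$, and to Klein's cubic. We rely on both descriptions.

A twist of a Fano variety can of course fail to have rational points. What we show is that the twists coming from \eqref{rho} always have them. As in \cite{ST}, the starting point is that twisted vector spaces are again vector spaces. In Sections~\ref{heis}--\ref{eleven}, $K$ may be any field of characteristic zero. The geometric statements quoted from \cite{MS} and \cite{GP} concern varieties and maps defined over $\overline{\Q}$, so they hold over $\Kbar$.

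\section{Twisted Heisenberg groups}\label{heis}

\subsection{The groups}
Let $p$ be odd, let $\Gamma=\Gal(\Kbar/K)$, and let $M$ be the $\Gamma$-module underlying $\rho$. By the hypothesis on the determinant, we can choose a $\Gamma$-equivariant perfect alternating pairing $e:M\times M\to\mu_p$. Let $H=\mu_p\times M$, with multiplication
\[
(s,m)(t,n)=(st\,e(m,n)^{1/2},\,m+n),
\]
the square root being taken in $\mu_p$. Let $G=H\rtimes\langle\iota\rangle$, where the involution $\iota$ acts by $(s,m)\mapsto(s,-m)$. Write $\sgn$ for the nontrivial character of $G/H$. The group $\Gamma$ acts on $G$ by automorphisms fixing $\iota$.

\subsection{Representations over $K$}
By a \emph{$K$-representation} of $G$ we mean a finite-dimensional $K$-vector space $V$, with a linear action of $G$ on $V\otimes\Kbar$ such that $\sigma(gv)=\sigma(g)\sigma(v)$ for all $\sigma\in\Gamma$. Duals, tensor products, and symmetric and exterior powers of $K$-representations are $K$-representations. If $V$ and $V'$ are $K$-representations, the spaces of $G$-equivariant and of $H$-equivariant maps $V\otimes\Kbar\to V'\otimes\Kbar$ are stable under $\Gamma$. They descend to $K$-vector spaces, which we denote by $\Hom_G(V,V')$ and $\Hom_H(V,V')$.

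\begin{lemma}\label{split}
Every irreducible representation of $G$ over $\Kbar$ on which $\mu_p$ acts nontrivially comes from a $K$-representation.
\end{lemma}

\begin{proof}
Fix $k\in\F_p^\times$. Let $\overline B$ be the $\Kbar$-algebra with basis $[m]$, for $m\in M$, and multiplication $[m][n]=e(m,n)^{k/2}[m+n]$. Since $e$ is perfect, $\overline B$ is a $p\times p$ matrix algebra. The rule $\sigma(c[m])=\sigma(c)[\sigma m]$ defines a semilinear action of $\Gamma$ by ring automorphisms. The fixed ring $B$ is a central simple algebra of degree $p$ over $K$. It contains
\[
j=\frac1p\sum_{m\in M}[m].
\]
One has
\[
j^2=\frac1{p^2}\sum_{n}[n]\sum_m e(m,n)^{k/2}=1,
\qquad
[n]\,j=\frac1p\sum_m e(n,m)^{k/2}[m]=j\,[-n].
\]
As $j\neq\pm1$, the algebra $B$ is not a division algebra. Its degree is prime, so $B\cong\End(V_k)$ for a $K$-vector space $V_k$ of dimension $p$.

Letting $(s,m)$ act by $s^k[m]$ and $\iota$ by $j$ makes $V_k$ a $K$-representation. Over $\Kbar$, its restriction to $H$ is the unique irreducible representation with central character $s\mapsto s^k$. Hence the representations in the statement are the $V_k$ and the $V_k\otimes\sgn$.
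\end{proof}

\subsection{Invariant surfaces}\label{surfaces}
Put $\PP=\Proj\Sym V_1\cong\PP^{p-1}_K$. The group $M$ acts on $\PP_{\Kbar}$, compatibly with $\Gamma$. Over $\Kbar$, in suitable bases, this is the usual Schr\"odinger action.

Let $p\ge7$. Consider the abelian surfaces $S\subset\PP_{\Kbar}$, without a chosen origin, which are embedded by a complete linear system of type $(1,p)$ and on which $M$ acts by translations. They form a $\Gamma$-stable locally closed subset of the Hilbert scheme, and hence a reduced variety $\MS(M)$ over $K$.

We recall the standard dictionary from \cite[\S1]{MS} and \cite[\S1]{GP}. For each such $S$, the group $M$ is the kernel of the polarization. Conversely, a very ample polarization of type $(1,p)$ with a canonical level structure determines exactly one such $S$. A general polarization of type $(1,p)$ is very ample. Thus $\MS(M)_{\Kbar}$ is an irreducible threefold birational to $\MA_p^{\rm lev}$, and $\MS(M)$ is a birational model of the twisted moduli space. Each $S$ is also stable under $\iota$. Indeed, inversion about a suitable origin is induced by a projective transformation which inverts $M$, and any such transformation lies in $M\iota$.

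\begin{lemma}\label{torsion}
A point of $\MS(M)(K)$ gives an abelian surface $A$ over $K$ with a polarization of type $(1,p)$ whose kernel is isomorphic to $M$ as a $\Gamma$-module.
\end{lemma}

\begin{proof}
The point is a surface $S\subset\PP$ defined over $K$. It is a torsor under the abelian surface $A=\Aut^0(S)$. The action of $M$ on $S_{\Kbar}$ is an injective homomorphism $M\to A(\Kbar)$, which is $\Gamma$-equivariant because the action on $\PP_{\Kbar}$ is. The map $a\mapsto t_a^*\mathcal O_S(1)\otimes\mathcal O_S(-1)$ is a polarization $A\to\mathrm{Pic}^0(S)=A^\vee$ defined over $K$, and its kernel is $M$.
\end{proof}

Note that $S$ itself is not required to have a rational point.

\subsection{Small primes}\label{small}
The same argument applies to curves. For $p=3$, the $H$-invariants in $\Sym^3V_1$ form a two-dimensional $K$-vector space, which over $\Kbar$ is the Hesse pencil. The Jacobian of any smooth member over $K$ has $3$-torsion $M$. For $p=5$, the existence of an elliptic curve with $5$-torsion $M$ is \cite[\S1]{ST}. For $p=2$, a representation into $\GL_2(\F_2)\cong S_3$ is given by a separable cubic polynomial $f$, and one takes $y^2=f(x)$.

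\section{Surfaces with a prescribed subgroup of $7$-torsion}\label{seven}

In this section $p=7$.

\subsection{Syzygies and twisted cubics}\label{syz}
We first state what we need from \cite{MS}. There is an irreducible representation $V'$ of $G$, with nontrivial central character, such that every $S\in\MS(M)(\Kbar)$ has a $G$-equivariant locally free resolution beginning
\[
0\longleftarrow\mathcal O_S\longleftarrow\mathcal O_\PP\longleftarrow
(V'\otimes\mathcal O_\PP(-3))^{\oplus3}
\overset{\alpha_S}{\longleftarrow}
(\sgn\otimes\,\Omega^3_\PP)^{\oplus2}\longleftarrow\cdots
\]
\cite[Theorem~3.2]{MS}. The map $\alpha_S$ is a $3\times2$ matrix, determined by $S$ up to row and column operations. Its entries lie in $U\otimes\Kbar$, where
\[
U=\Hom_G\bigl(\sgn\otimes\,\Omega^3_\PP,\;V'\otimes\mathcal O_\PP(-3)\bigr)
=\Hom_G\bigl(\sgn\otimes\,\textstyle\bigwedge^3V_1,\;V'\bigr).
\]
By Lemma~\ref{split}, $U$ is a vector space over $K$. It has dimension four, and $U\otimes\Kbar$ is an irreducible representation of the group $\SL_2(\F_7)$ normalizing $G$ \cite[3.3, 3.4]{MS}.

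The $2\times2$ minors of $\alpha_S$ span a three-dimensional space $I_S$ of quadrics on $\PP^3=\Proj\Sym U$, and they cut out a possibly degenerate twisted cubic. In a suitable basis $u_0,u_1,u_2,u_3$ of $U\otimes\Kbar$, every $I_S$ lies in
\begin{equation}\label{J}
J=\langle\,u_1u_2,\ u_2u_3,\ u_3u_1,\ u_1^2+u_0u_3,\ u_2^2+u_0u_1,\ u_3^2+u_0u_2,\ u_0^2\,\rangle
\end{equation}
\cite[3.5, 3.6, 4.1]{MS}. Let $Y_7\subset\Gr(3,J)$ consist of all three-dimensional subspaces of $J$ which are spanned by the minors of a $3\times2$ matrix of linear forms and cut out a curve. The main result of \cite[\S4]{MS} is that $Y_7$ is a smooth prime Fano threefold of genus $12$, and that $S\mapsto I_S$ is a birational map to $Y_7$.

\subsection{Descent}
Applying $\sigma\in\Gamma$ to the resolution of $S$ gives a resolution of $\sigma S$ of the same shape. So $I_{\sigma S}=\sigma(I_S)$. It follows that the subvariety $Y_7$ of $\Gr(3,\Sym^2U)$ and the birational map $\MS(M)\dashrightarrow Y_7$ are defined over $K$.

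The space $J$ is also defined over $K$, although the basis $u_i$ need not be. To see this, let $J'\subset J$ be the span of all the $I_S$. It is stable under both $\Gamma$ and $\SL_2(\F_7)$, and $3<\dim J'\le7$. The symmetric square of a four-dimensional irreducible representation of $\SL_2(\F_7)$ is the sum of irreducible representations of dimensions $3$ and $7$. Hence $J'=J$.

\subsection{The pencil through a point}
We now construct points of $Y_7$ by asking the twisted cubic to pass through a given point. For other constructions relating $\PP^3$ and $Y_7$ over $\C$, see \cite{MR}.

For a geometric point $x\in\PP^3$, let $U_x$ and $J_x$ be the spaces of elements of $U\otimes\Kbar$ and of $J$ vanishing at $x$. The quadrics \eqref{J} have no common zero, so these spaces have dimensions $3$ and $6$. Put
\[
R_x=\ker\bigl(U_x\otimes J_x\longrightarrow\Sym^3U\otimes\Kbar\bigr),
\]
the map being multiplication. The source has dimension $18$. The image consists of cubics singular at $x$, and these form a space of dimension $16$. Thus $\dim R_x\ge2$ for every $x$.

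\begin{lemma}\label{special}
At $x_0=(1:0:0:0)$, the space $R_{x_0}$ has dimension two. It consists of the tensors
\begin{equation}\label{r0}
c_1\,u_1\otimes u_2u_3+c_2\,u_2\otimes u_3u_1+c_3\,u_3\otimes u_1u_2,
\qquad c_1+c_2+c_3=0.
\end{equation}
\end{lemma}

\begin{proof}
An element of $R_{x_0}$ is a relation
\begin{multline*}
\ell_1(u_1^2+u_0u_3)+\ell_2(u_2^2+u_0u_1)+\ell_3(u_3^2+u_0u_2)\\
+n_1u_2u_3+n_2u_3u_1+n_3u_1u_2=0,
\end{multline*}
where the $\ell_i$ and $n_i$ are linear forms in $u_1,u_2,u_3$. The terms containing $u_0$ give $\ell_1u_3+\ell_2u_1+\ell_3u_2=0$. Hence there are scalars $a,b,c$ with
\[
\ell_1=cu_1-bu_2,\qquad \ell_2=au_2-cu_3,\qquad \ell_3=bu_3-au_1.
\]
The coefficients of $u_1^3$, $u_2^3$, $u_3^3$ in the relation are then $c$, $a$, $b$. So all the $\ell_i$ vanish. In the remaining relation, reduction modulo $u_i$ shows that $u_i$ divides $n_i$. This gives \eqref{r0}.
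\end{proof}

The locus $\Omega\subset\PP^3$ where $\dim R_x=2$ is therefore open and nonempty. It is defined over $K$, and over it the $R_x$ form a vector bundle of rank two defined over $K$. Let $Z\to\Omega$ be its bundle of lines. Then $Z$ is a $K$-rational variety of dimension four.

Given $(x,r)\in Z$, choose a basis $\ell_1,\ell_2,\ell_3$ of $U_x$ and write $r=\sum\ell_i\otimes q_i$. The space $I(r)=\langle q_1,q_2,q_3\rangle\subset J$ does not depend on the basis. Since $\sum\ell_iq_i=0$, exactness of the Koszul complex of $\ell_1,\ell_2,\ell_3$ shows that the $q_i$ are the signed minors of a $3\times2$ matrix of linear forms with first column $(\ell_i)$.

Let $Z^\circ\subset Z$ be the open subset where $\dim I(r)=3$ and the zero locus of $I(r)$ has dimension at most one. It is defined over $K$. It is nonempty, because \eqref{r0} with $c_1c_2c_3\neq0$ gives three concurrent lines. We obtain a $K$-morphism
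\begin{equation}\label{param7}
Z^\circ\longrightarrow Y_7,\qquad (x,r)\longmapsto I(r).
\end{equation}

Its fibres have dimension at most one. Indeed, if $I(r)=I$ then $r$ is a linear syzygy of $I$, and by the Hilbert--Burch theorem these syzygies form a two-dimensional vector space. Moreover $r$ is a tensor of rank three, so it determines $U_x$ and hence $x$. Since $Y_7$ is an irreducible threefold, \eqref{param7} is dominant.

\subsection{Geometric summary}
We have shown that $Y_7$ is unirational over $K$, so that it has a rational point. In characteristic zero, a form of a smooth prime Fano threefold of genus $12$ with a rational point is rational \cite[Theorem~1.1]{KP}. This proves the following theorem.

\begin{theorem}\label{thm7}
Let $K$ be a field of characteristic zero, and let $M$ be a two-dimensional Galois module over $\F_7$ with cyclotomic determinant. Then $\MS(M)$ is rational over $K$.
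\end{theorem}

Only the unirationality is needed for Theorem~\ref{main}.

\section{Surfaces with a prescribed subgroup of $11$-torsion}\label{eleven}

In this section $p=11$. For a vector space $W$, we write $\PP(W)$ for the space of lines in $W$.

\subsection{Quadrics and Klein's cubic}
As a representation of $H$, the space $\Sym^2V_1$ is a sum of six copies of $V_2$. So
\[
W=\Hom_H(V_2,\Sym^2V_1)
\]
is a $K$-vector space of dimension six. We use the following results of Gross and Popescu \cite[\S\S1--2, in particular Theorem~2.6]{GP}. A general $S\in\MS(M)(\Kbar)$ lies on exactly $22$ independent quadrics, which define a two-dimensional subspace $W_S\subset W\otimes\Kbar$. The map $S\mapsto W_S$ is birational onto a smooth threefold $Y_{11}\subset\Gr(2,W)$, which is a linear section of codimension five. Let $N$ be the five-dimensional space of alternating forms on $W\otimes\Kbar$ vanishing on $Y_{11}$. Then
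\[
X=\{\omega\in\PP(N):\Pf(\omega)=0\}
\]
is isomorphic over $\Kbar$ to the smooth cubic $\sum_{i\in\Z/5}x_i^2x_{i+1}=0$.

Clearly $W_{\sigma S}=\sigma(W_S)$ for $\sigma\in\Gamma$. Hence $Y_{11}$ and the birational map $\MS(M)\dashrightarrow Y_{11}$ are defined over $K$. So are $N$ and $X$.

\subsection{A rational point on the cubic}
Choose $K$-bases of $W$ and $N$. The equation of $X$ is then the Pfaffian of an alternating $6\times6$ matrix of linear forms in five variables, with coefficients in $K$. Here it matters that $W$ itself is defined over $K$, and not only $\PP(W)$.

Alexeev and Schreieder \cite[Theorem~1.4]{AS} prove that, over any field of characteristic different from two, the Pfaffian of an alternating $6\times6$ matrix of linear forms in four variables has a nontrivial zero. Setting one of our variables equal to zero, we conclude that $X(K)\neq\emptyset$. A smooth cubic hypersurface of dimension at least two with a rational point is unirational \cite{Kol}. So $X$ is unirational over $K$.

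\subsection{From the cubic to the moduli space}
We pass from $X$ to $Y_{11}$ by the classical correspondence between these threefolds; see \cite{Kuz}. We give the argument to show that it works over $K$. Put
\begin{align*}
X'&=\{(\omega,w)\in X\times\PP(W):\omega(w,\cdot)=0\},\\
Y'&=\{(\Pi,w)\in Y_{11}\times\PP(W):w\subset\Pi\}.
\end{align*}
A form of rank two would be a singular point of $X$, so every $\omega\in X$ has rank four. Thus $X'$ and $Y'$ are the projectivizations of vector bundles of rank two on $X$ and $Y_{11}$. In particular they are geometrically irreducible, and $X'$ is unirational over $K$.

For $w\in\PP(W)$ consider the linear map
\[
\phi_w:N\longrightarrow(W/w)^*,\qquad\omega\longmapsto\omega(w,\cdot),
\]
which is well defined up to a scalar. The fibre of $X'$ over $w$ is $\PP(\ker\phi_w)$. A plane $\langle w,w'\rangle$ belongs to $Y_{11}$ exactly when $\omega(w,w')=0$ for all $\omega\in N$. So the fibre of $Y'$ over $w$ is $\PP(\ker\phi_w^{\,t})$.

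The source and target of $\phi_w$ both have dimension five, so these two kernels have the same dimension. Hence $X'$ and $Y'$ have the same image $Q\subset\PP(W)$, and their generic fibres over $Q$ are projective spaces of the same dimension over $K(Q)$. Therefore $X'$ and $Y'$ are birational over $K$. It follows that $Y'$, and with it $Y_{11}$, is unirational over $K$.

\subsection{Geometric summary}
We have proved the following.

\begin{theorem}\label{thm11}
Let $K$ be a field of characteristic zero, and let $M$ be a two-dimensional Galois module over $\F_{11}$ with cyclotomic determinant. Then $\MS(M)$ is unirational over $K$.
\end{theorem}

Unlike in Theorem~\ref{thm7}, rationality fails here, even over $\Kbar$ \cite{GP}.

\section{Number fields}\label{numberfields}

From now on $K$ is a number field.

\subsection{Endomorphisms}\label{endos}
Let $p=7$ or $11$. By Theorems~\ref{thm7} and~\ref{thm11} there is a dominant $K$-morphism $T\to\MS(M)$, with $T$ a nonempty open subset of an affine space. Apply Lemma~\ref{torsion} over $K(T)$ and shrink $T$. This gives a family of $(1,p)$-polarized abelian surfaces $A_t$ over $T$, such that $\rho$ occurs in $A_t$ for every $t\in T(K)$.

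The family dominates the moduli space of $(1,p)$-polarized surfaces. So its topological monodromy group has finite index in the paramodular group, and its $2$-adic monodromy group contains an open subgroup of $\Sp_4(\Z_2)$. By Hilbert irreducibility for $\ell$-adic Lie groups \cite[\S10.6]{Ser}, the same holds for the Galois image on the $2$-adic Tate module of $A_t$, for all $t\in T(K)$ outside a thin set.

For such $t$, every geometric endomorphism of $A_t$ commutes with an open subgroup of $\Sp_4(\Z_2)$. Hence $\End(A_{t,\Kbar})=\Z$. These $t$ are Zariski dense, and a surface with endomorphism ring $\Z$ has at most one polarization of type $(1,p)$. So the corresponding $A_t$ fall into infinitely many $\Kbar$-isomorphism classes.

\subsection{An obstruction from inertia}\label{inertia}
For the converse we bound the action of inertia, as in \cite{Chi}. Let $A$ be an abelian variety of dimension $g$ over $K$, let $v\nmid p$ be a finite place, and let $\tau$ lie in an inertia group at $v$. The characteristic polynomial of $\tau$ on the $p$-adic Tate module has integer coefficients, and its roots are roots of unity \cite[Expos\'e~IX, 3.6 and 4.3]{SGA}. Each root therefore has an order $n$ with $\varphi(n)\le2g$.

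Suppose that $\rho$ is a subquotient of $A[p]$ and that $\rho(\tau)$ has an eigenvalue of order $m$ in $\overline{\F}_p^\times$. This eigenvalue is the reduction of one of the roots, so $m$ divides one of these $n$. Hence
\begin{equation}\label{bound}
\varphi(m)\le2g.
\end{equation}
For $g=2$ this forces $m\le12$. Representations with large $m$ are supplied by the next lemma.

\begin{lemma}\label{twist}
Let $\rho_0$ be as in \eqref{rho}. Let $D\subset\SL_2(\F_p)$ be a cyclic subgroup of order $m$ prime to $p$, normalized by the image of $\rho_0$. Then there are a representation $\rho$ with cyclotomic determinant and a place $v\nmid p$ at which the image of inertia is $D$.
\end{lemma}

\begin{proof}
Make $D$ a $\Gamma$-module by conjugation through $\rho_0$. For any continuous cocycle $c:\Gamma\to D$, the map $\rho(\sigma)=c(\sigma)\rho_0(\sigma)$ is a representation with the same determinant as $\rho_0$.

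Let $K'/K$ be a finite Galois extension which contains $\mu_m$ and trivializes $\rho_0$. Over $K'$, identify $D$ with $\mu_m$. Choose a finite place $v\nmid pm$ which splits completely in $K'$. Choose $a\in K'^\times$ with valuation one at one place above $v$ and valuation zero at the others. Let $c$ represent the corestriction to $K$ of the Kummer class of $a$.

On a decomposition group at $v$, the representation $\rho_0$ is trivial and $c$ is a product of local Kummer characters, one for each place above $v$. One of these maps inertia onto $D$, and the others are unramified. So $\rho$ maps inertia onto $D$.
\end{proof}

A generator of $D$ is semisimple of determinant one, so its eigenvalues have order exactly $m$.

Now let $p\ge13$. Take an elliptic curve $E$ over $\Q$ with complex multiplication by the ring of integers $\mathcal O$ of $\Q(\sqrt{-7})$, and let $\rho_0$ be the action of $\Gamma$ on $E[p]$. Its image normalizes the Cartan subgroup $(\mathcal O/p)^\times$, and hence the subgroup $D$ of elements of norm one. This subgroup is cyclic, of order $p-1$ if $p$ splits in $\mathcal O$ and of order $p+1$ if $p$ is inert. The prime $13$ is inert, so $m\ge14$ in every case. By \eqref{bound}, the representation given by Lemma~\ref{twist} is not a subquotient of the $p$-torsion of any abelian surface over $K$.

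If $\sqrt{-7}\notin K$, this representation is absolutely irreducible. Its image contains $D$, together with an element exchanging the two eigenlines of $D$.

\subsection{Arithmetic summary}
For $p\le5$, \S\ref{small} gives an elliptic curve $E$ with $E[p]\cong\rho$, and then $\rho$ occurs in $E\times E$. Together with \S\ref{endos} and \S\ref{inertia}, this proves our main result.

\begin{theorem}\label{main}
Let $K$ be a number field and $p$ a prime. Every representation $\rho:\Gal(\Kbar/K)\to\GL_2(\F_p)$ with cyclotomic determinant occurs in an abelian surface over $K$ if and only if $p\le11$. More precisely:
\begin{enumerate}
\item If $p=7$ or $11$, then every such $\rho$ is the kernel of a polarization on infinitely many abelian surfaces $A$ over $K$, pairwise non-isomorphic over $\Kbar$, with $\End(A_{\Kbar})=\Z$.
\item If $p\ge13$, then some such $\rho$ is not a subquotient of $A[p]$ for any abelian surface $A$ over $K$.
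\end{enumerate}
\end{theorem}

\section{Complements}\label{complements}

\subsection{Gluing to an elliptic curve}
Theorem~\ref{main} has content even when $\rho$ comes from an elliptic curve.

\begin{corollary}
Let $E$ be an elliptic curve over a number field $K$, and let $p=7$ or $11$. There are infinitely many abelian surfaces $A$ over $K$, with $\End(A_{\Kbar})=\Z$, admitting an embedding $E[p]\to A$ over $K$ such that the quotient of $E\times A$ by its graph is principally polarized.
\end{corollary}

\begin{proof}
Take $M=E[p]$. The pairing on the kernel of the polarization $\lambda$ of Lemma~\ref{torsion} is the commutator pairing $e$ of $H$, or its inverse, according to conventions. We were free to choose $e$, so we can make this pairing inverse to the Weil pairing of $E$. Let $\lambda_E$ be the principal polarization of $E$. The graph is then a maximal isotropic subgroup of the kernel $E[p]\times M$ of $p\lambda_E\times\lambda$. So this polarization descends to a principal polarization on the quotient \cite[\S23]{Mum}.
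\end{proof}

\subsection{Dimension three}
For $g=3$, the bound \eqref{bound} says that $m\le14$ or $m=18$. The representations of \S\ref{inertia} violate this for all $p\ge19$, since $19$ is inert in $\Q(\sqrt{-7})$. For $p=17$, apply Lemma~\ref{twist} to the sum of the trivial and cyclotomic characters, with $D$ the diagonal subgroup of $\SL_2(\F_{17})$, of order $16$. Thus for every $p\ge17$ some $\rho$ occurs in no abelian threefold over $K$. For $p\le11$ every $\rho$ occurs in one, by Theorem~\ref{main}. The only prime we cannot decide in dimension three is $p=13$.

\end{document}
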